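\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\TT{\mathbb{T}}
\newcommand\calA{\mathcal{A}}
\newcommand\calE{\mathcal{E}}
\newcommand\calN{\mathcal{N}}
\newcommand\eps{\varepsilon}
\newcommand\rot{\operatorname{rot}}
\newcommand\tr{\operatorname{tr}}
\newcommand\DC{\operatorname{DC}}

\begin{document}

\title[Discontinuity of the measure of the spectrum]
{Discontinuity of the measure of the spectrum for two-frequency Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider discrete Schr\"odinger operators with a small analytic potential on the two-dimensional torus. For a generic such potential we prove that the Lebesgue measure of the spectrum, as a function of the frequency, is discontinuous at every point of a given Diophantine class. The size of the jump does not tend to zero with the potential. The proof conjugates the transfer matrices to a slowly varying periodic system.
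\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{Quasi-periodic operators}
Let $\TT=\RR/2\pi\ZZ$. A continuous function $V:\TT^d\to\RR$, a frequency $\alpha\in\TT^d$ and a phase $x\in\TT^d$ define an operator on $\ell^2(\ZZ)$:
$$
(H_{\alpha,V,x}\psi)_k=\psi_{k+1}+\psi_{k-1}+V(x+k\alpha)\psi_k .
$$
We denote by $\Sigma(\alpha,V)$ the union of the spectra of these operators over all $x$, and by $|\Sigma(\alpha,V)|$ its Lebesgue measure. If the translation by $\alpha$ is minimal, the spectra for all $x$ coincide.

The set $\Sigma(\alpha,V)$ is compact and depends continuously on $(\alpha,V)$ in the Hausdorff metric (one localizes approximate eigenvectors to windows of fixed length, cf. \cite{AS}). Hence its measure is upper semi-continuous.

\subsection{The continuity problem}
The measure can jump at rational frequencies. Whether it is continuous at irrational ones is an old problem, which grew out of the Aubry--Andr\'e conjecture.

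For $d=1$ there are many positive results. If $V=2\mu\cos x$, the measure equals $|4-4|\mu||$ for every irrational $\alpha$ \cite{AMS,La,JK,AK}. Convergence along continued fraction approximants was proved, at positive Lyapunov exponent, by Jitomirskaya and Krasovsky \cite{JK} for analytic $V$; see \cite{JMv} for rough $V$. Jitomirskaya and Marx \cite{JMx} treated all analytic $V$ and all irrational $\alpha$: along suitable rational approximants the spectra converge up to null sets. They also proved Last's conjecture on the intersection of the spectra over all phases; for later work on it see \cite{CGYZ,X}.

As far as we know, for $d\geq2$ the continuity problem has been open even for small analytic $V$ at a Diophantine frequency, where the operator itself is well understood \cite{DiS,El}. We show that the answer is negative already in this case.

\subsection{Discontinuity}
From now on $d=2$. For $m\in\ZZ^2$ let $|m|=|m_1|+|m_2|$ and $\langle m\rangle=\max(1,|m|)$. Let $|\theta|_\TT$ be the distance from $\theta$ to $2\pi\ZZ$. For $\gamma>0$ and $\tau>2$ put
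$$
\DC(\gamma,\tau)=\{\alpha\in\TT^2:\ |m\cdot\alpha|_\TT\geq\gamma|m|^{-\tau}\ \text{for all }m\neq0\}.
$$
The complement of this set has measure $O(\gamma)$. For $h>0$ let $\calA_h$ be the Banach space of real functions $V=\sum V_me^{im\cdot x}$ with
$$
\|V\|_h=\sum_m|V_m|\,e^{h|m|+\sqrt{|m|}}<\infty .
$$
Its elements are holomorphic in the strip of width $h$, and it contains all real functions holomorphic in a wider strip.

\begin{Thm}\label{T:main}
For every $h>0$ there is $c>0$ with the following property. For all $\gamma>0$ and $\tau>2$ there is $\eps_0>0$ such that:
\begin{enumerate}
\item $|\Sigma(\alpha,V)|>4-c$ whenever $\alpha\in\DC(\gamma,\tau)$ and $\|V\|_h<\eps_0$.
\item For $V$ in a dense $G_\delta$ subset of the ball $\|V\|_h<\eps_0$, every $\alpha\in\DC(\gamma,\tau)$ is a limit of frequencies $\alpha'$ with $|\Sigma(\alpha',V)|<4-2c$.
\end{enumerate}
In particular, for such $V$ the function $\alpha\mapsto|\Sigma(\alpha,V)|$ is discontinuous at every point of $\DC(\gamma,\tau)$.
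\end{Thm}

\subsection{Remarks}

1) Assertion (1) is a classical consequence of KAM theory, and we prove it only for completeness. The new assertion is (2). Note that $c$ depends only on $h$, while $\eps_0$ may be taken arbitrarily small.

2) The inequality in (2) is an open condition on $\alpha'$. So the frequencies $\alpha'$ may all be taken Diophantine (with varying constants), or all rational. They are not best approximations of $\alpha$, and we claim nothing about convergence along best approximations.

3) Potentials which depend on only two of the variables give counterexamples for every $d>2$.

4) Bourgain \cite{Bo} used near resonances between two frequencies to produce point spectrum at small coupling. Thinning a spectrum by slowly moving the gaps of a periodic operator is an idea of Avila \cite{Av}, who used it for limit periodic potentials; see also \cite{FK} on adiabatic quasi-periodic operators. In our setting the perturbation must be small in an analytic norm, and the thin bands must stay in place when the phase varies.

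\subsection{The idea of the proof}
We replace $\alpha$ by a nearby frequency $\alpha^0$ of finite order $q$ which satisfies a relation $\lambda\cdot\alpha^0=0$, with $q$ exponentially large in $|\lambda|$. This is impossible with one frequency. The gaps of the resulting periodic operator are about $1/q$ apart, and the function $q^{-1}\cos(\lambda\cdot x)$ is small in $\calA_h$.

We add a small multiple of this function to $V$ and let $\lambda\cdot x$ drift very slowly. Each gap then sweeps out an interval of length comparable to $1/q$, and these intervals are disjoint. For a positive proportion of them, the problem reduces to a periodic system with thin bands which does not depend on the phase.

\subsection{Organization of the paper}
Section \ref{S:coc} contains the normal forms that we use, and the proof of assertion (1). Section \ref{S:per} deals with slowly varying periodic systems. Assertion (2) is proved in Section \ref{S:proof}.

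\section{Some statements about cocycles}\label{S:coc}

\subsection{Rotation numbers}
Put
$$
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
P_\pm=\begin{pmatrix}1&\mp i\\ \mp i&-1\end{pmatrix},\qquad R_\rho=e^{\rho J}.
$$
Then $J,P_+,P_-$ is a basis of $\mathfrak{sl}(2,\CC)$, and $R_\rho P_\pm R_{-\rho}=e^{\pm2i\rho}P_\pm$.

Let $A:\TT^2\to SL(2,\RR)$ be a continuous map with a chosen lift to the universal cover. For $A=R_\rho e^F$ with $F$ small we use the obvious lift. Let $\rot_x(\alpha,A)\in\RR$ be the average angle per step by which the products $A(x+(k-1)\alpha)\cdots A(x)$ turn a vector. The limit exists for every $x$, since a translation is uniquely ergodic on each orbit closure \cite{He,JMo}.

The rotation number is unchanged if $A$ is replaced by its conjugate $B(x+\alpha)^{-1}A(x)B(x)$, with $B$ homotopic to a constant. It is monotone with respect to pointwise comparison of the lifted maps of the angle. In particular, for small $F$,
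\begin{equation}\label{E:rot}
\rot_x(\alpha,R_\rho e^F)=\rho+O(\sup|F|).
\end{equation}

\subsection{Removing non-resonant modes}
A \emph{weight} is an even subadditive function $\omega:\ZZ^2\to[0,\infty)$ with $\omega(0)=0$. Matrix functions with
$$
|F|_\omega=\sum_m|F_m|e^{\omega(m)}<\infty
$$
form a Banach algebra. We write $|F|_0$ when $\omega=0$.

Fix $\alpha$ and $\rho$. The operator $LY=R_{-\rho}Y(\cdot+\alpha)R_\rho-Y$ multiplies the \emph{modes} $e^{im\cdot x}J$ and $e^{im\cdot x}P_\pm$ by
$$
e^{im\cdot\alpha}-1\qquad\text{and}\qquad e^{i(m\cdot\alpha\mp2\rho)}-1
$$
respectively. Given $0<\eta\leq1$, we call a mode \emph{$\eta$-resonant} if this factor has modulus less than $\eta$. Let $\Pi$ be the projection onto the $\eta$-resonant modes. The next statement is a version of a lemma of Hou and You \cite{HY}.

\begin{Lem}\label{L:elim}
There are absolute constants $c_0,C>0$ such that for every $\mathfrak{sl}(2,\CC)$-valued $F$ with $|F|_\omega\leq c_0\eta$ one can find $Y$ and $\Phi(F)$ with
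$$
e^{-Y(x+\alpha)}R_\rho e^{F(x)}e^{Y(x)}=R_\rho e^{\Phi(F)(x)},\qquad \Pi\Phi(F)=\Phi(F),
$$
$$
|Y|_\omega\leq C|F|_\omega/\eta,\qquad |\Phi(F)-\Pi F|_\omega\leq C|F|_\omega^2/\eta .
$$
Both $Y$ and $\Phi(F)$ are traceless, holomorphic in $F$, real for real $F$, and independent of $\omega$. The operator norm of $D\Phi(F)-\Pi$ is at most $C|F|_\omega/\eta$.
\end{Lem}

\begin{proof}
For small $Y,Z,F$ write
$$
e^{-Y-Z}e^Fe^Y=\exp\big(F-Z+\Theta(Y,Z,F)\big).
$$
The map $\Theta$ is holomorphic, has no linear part, and $\Theta(Y,0,0)=0$. Put $s=|Z|_\omega+|F|_\omega$. Then
$$
\Theta=O\big(s(s+|Y|_\omega)\big),\qquad \partial_Y\Theta=O(s),\qquad \partial_Z\Theta=O(s+|Y|_\omega).
$$
On $\ker\Pi$ the operator $L$ has an inverse of norm $O(1/\eta)$. Hence
$$
Z\mapsto(1-\Pi)\big(F+\Theta(L^{-1}Z,Z,F)\big)
$$
is a contraction of a ball of radius $O(|F|_\omega)$ in $\ker\Pi$, provided that $|F|_\omega/\eta$ is small. Let $Z$ be the fixed point, obtained by iteration from $0$. Take $Y=L^{-1}Z$ and $\Phi(F)=\Pi(F+\Theta)$. The last assertion follows from Cauchy's estimate, after decreasing $c_0$.
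\end{proof}

\subsection{Reduction to a rotation}
Let $K$ be a positive integer and $\lambda=(K,1)$. We also allow $K=\infty$, and then put $\lambda=0$. Given $0<\gamma_1\leq1$ and $\tau_1>0$, we say that $(\alpha,\rho)$ is \emph{$K$-admissible} if for all $m$ with $|m|\leq2K$
\begin{align}
|m\cdot\alpha|_\TT&\geq\gamma_1\langle m\rangle^{-\tau_1}\quad\text{unless }m\in\ZZ\lambda,\label{E:D1}\\
|m\cdot\alpha-2\rho|_\TT&\geq\gamma_1\langle m\rangle^{-\tau_1}.\label{E:D2}
\end{align}
The following is the scheme of Dinaburg and Sinai \cite{DiS}. The term $\sqrt{|m|}$ in our norm allows it to run with no loss in the width of the strip.

\begin{Prop}\label{P:kam}
There is $C_1=C_1(\gamma_1,\tau_1)$ with the following property. Let $(\alpha,\rho)$ be $K$-admissible and let $h'>0$. Let $F_0$ be $\mathfrak{sl}(2,\RR)$-valued, with
$$
\|F_0\|_{h'}\leq1/C_1,\qquad \rot_0(\alpha,R_\rho e^{F_0})=\rho .
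$$
Put $\omega'(m)=h'|m|$. Then there is $B:\TT^2\to SL(2,\RR)$ with $|B-I|_{\omega'}\leq C_1\|F_0\|_{h'}$ such that
$$
B(x+\alpha)^{-1}R_\rho e^{F_0(x)}B(x)=R_\rho e^{F(x)} .
$$
If $K=\infty$, then $F=0$. Otherwise $F=fJ+F^\circ$, where $|F^\circ|_{\omega'}\leq1$, the function $F^\circ$ involves only $m\in\ZZ\lambda\setminus\{0\}$ and $|m|>2K$, and $f$ is a constant of size $O(\sup|F^\circ|)$.
\end{Prop}

\begin{proof}
Put
$$
\omega_k(m)=h'|m|+\frac{\sqrt{|m|}}{k+1},\qquad \eta_k=\tfrac12\gamma_14^{-k\tau_1},\qquad e_k=|F_k|_{\omega_k}.
$$
We define $Y_k$ and $F_{k+1}=\Phi(F_k)$ by Lemma \ref{L:elim} with $\eta=\eta_k$. The last step is the first $k$ with $4^k\geq2K$.

By admissibility, the only $\eta_k$-resonant modes with $|m|\leq\min(4^k,2K)$ are among the $e^{im\cdot x}J$ with $m\in\ZZ\lambda$. Thus $F_{k+1}=f_{k+1}J+F_{k+1}^\circ$, where $f_{k+1}$ is a constant and all modes of $F^\circ_{k+1}$ have
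$$
|m|\geq\min(4^k,K)\geq4^{k-2}.
$$
The rotation number is still $\rho$. So \eqref{E:rot}, applied with $\rho+f_{k+1}$ in place of $\rho$, gives $f_{k+1}=O(\sup|F_{k+1}^\circ|)$. Since $|F_{k+1}|_{\omega_k}\leq Ce_k$, we obtain
$$
e_{k+1}\leq Ce_k\exp\big(-2^{k-2}/(k+2)^2\big).
$$
Therefore $\sum e_k/\eta_k\leq C(\gamma_1,\tau_1)e_0$. For small $e_0$ this justifies every step by induction, and $B=e^{Y_0}e^{Y_1}\cdots$ has the required properties.
\end{proof}

\subsection{Transfer matrices}\label{SS:tr}
Let
$$
A_{E,V}=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix},\qquad N=\begin{pmatrix}0&0\\-1&0\end{pmatrix}.
$$
Then $A_{E+u,V+W}=A_{E,V}\,e^{(u-W)N}$. We recall the following facts from \cite{JMo,DeS}. The function $E\mapsto\rot_x(\alpha,A_{E,V})$ is continuous and non-increasing, and it goes from $\pi$ to $0$. It is locally constant exactly outside the spectrum of $H_{\alpha,V,x}$. If its value at $E$ is $\rho\in(0,\pi)$, then comparison with constant potentials gives $|E-2\cos\rho|\leq\sup|V|$.

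Write $A_{2\cos\rho,0}=U_\rho R_\rho U_\rho^{-1}$, with $U_\rho\in SL(2,\RR)$ continuous in $\rho\in(0,\pi)$. The matrix $Q_\rho=U_\rho^{-1}NU_\rho$ is nilpotent and non-zero, and $JQ_\rho=U_\rho^TJNU_\rho\geq0$. Hence
\begin{equation}\label{E:Q}
Q_\rho=-aJ+bP_++\bar bP_-,\qquad a=2|b|>0 .
\end{equation}

Suppose that $(\alpha,\rho)$ is $K$-admissible, $\rot_0(\alpha,A_{E,V})=\rho$, and $\|V\|_{h'}$ is small. Then Proposition \ref{P:kam} applies to $F_0=(E-2\cos\rho-V)Q_\rho$. For all $u$ and $W$, the map $U_\rho B$ conjugates $A_{E+u,V+W}$ over $\alpha$ to
\begin{equation}\label{E:conj}
R_\rho\,e^{F}e^{(u-W)Q},\qquad Q=B^{-1}Q_\rho B .
\end{equation}

\begin{Cor}\label{C:lower}
For all $h,c,\gamma>0$ and $\tau>2$ there is $\eps_0>0$ such that $|\Sigma(\alpha,V)|>4-c$ whenever $\alpha\in\DC(\gamma,\tau)$ and $\|V\|_h<\eps_0$.
\end{Cor}

\begin{proof}
Take $\tau_1=\tau$, and let $D$ be the set of $\rho\in[\theta,\pi-\theta]$ such that $(\alpha,\rho)$ is $\infty$-admissible. If $\theta$ and $\gamma_1\leq\gamma$ are small, independently of $\alpha$, then the image of $D$ under $2\cos$ has measure greater than $4-c/2$.

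Put $\varphi(E)=2\cos\rot_0(\alpha,A_{E,V})$, and let $S$ be the set of energies whose rotation number lies in $D$. For $E\in S$ we have \eqref{E:conj} with $F=0$. So the transfer matrices at $E$ are bounded, and $S\subset\Sigma(\alpha,V)$.

Moreover, $R_\rho e^{uQ}=R_\rho e^{uQ_\rho}e^{O(\eps_0|u|)}$, and $R_\rho e^{uQ_\rho}$ is conjugate to the constant elliptic matrix $A_{2\cos\rho+u,0}$. By \eqref{E:rot},
$$
\varphi(E+u)=\varphi(E)+u+O(\eps_0|u|)\qquad(E\in S,\ u\to0).
$$
Hence $4-c/2<|\varphi(S)|\leq(1+O(\eps_0))|S|$.
\end{proof}

\section{Slowly varying periodic systems}\label{S:per}

\subsection{The setting}\label{SS:per}
Fix $\Lambda\geq1$, and let $0<\delta\leq\eps\leq1/\Lambda$. Consider a $C^1$ map $\Xi:[-2\eps,2\eps]\times\TT\to\mathfrak{sl}(2,\RR)$ such that
\begin{equation}\label{E:hyp}
|\Xi|+|\partial_w\Xi|\leq\Lambda\eps,\qquad J\partial_u\Xi\geq\Lambda^{-1}I .
\end{equation}
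The last matrix is symmetric because $\Xi$ is traceless. The equation
\begin{equation}\label{E:ode}
\psi'(s)=\Xi(u,w_0+\delta s)\psi(s)
\end{equation}
has period $T=2\pi/\delta$. Let $\Psi(s,s')$ be its propagator, and let $r(u)$ be the average angular velocity of its solutions. The function $r$ is continuous and does not depend on $w_0$. The monodromy is elliptic exactly on the set of \emph{bands}
$$
\calE=\{u:\ Tr(u)\notin\pi\ZZ\}.
$$
Thus $r$ is constant on every interval which does not meet $\calE$. In this section the constants $C$ depend only on $\Lambda$.

\begin{Prop}\label{P:per}
\begin{enumerate}
\item The set $\calE$ is a union of at most $C\eps/\delta$ intervals.
\item Let $\nu>0$, and let $\Gamma$ be the set of $u$ such that $\Xi(u,w)$ is symmetric and of norm at least $\nu$ for some $w$. Then
$$
|\calE\cap\Gamma|\leq\frac{C\eps}{\delta}\exp\Big(-\frac{\nu^2}{C\eps\delta}\Big).
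$$
\item Let $\eps\leq\sigma\leq1$ and $|u|\leq\eps$, and let $\delta/\eps$ be sufficiently small. Suppose that
$$
M_k=e^{\Xi(u,w_0+k\delta)}e^{Z_k},\qquad Z_k\in\mathfrak{sl}(2,\RR),\quad |Z_k|\leq\sigma\delta .
$$
Then the average rotation of the products $M_{k-1}\cdots M_0$, if it exists, lies between $r(u+C\sigma\delta)$ and $r(u-C\sigma\delta)$.
\end{enumerate}
\end{Prop}

\begin{proof}
The angular velocity at a unit vector $\psi$ is $-\langle\psi,J\Xi\psi\rangle$. It is $O(\eps)$, and it decreases in $u$ at a rate of at least $1/\Lambda$. So $r$ is non-increasing and $|r|\leq C\eps$. This proves (1).

The same observation, with Gronwall's inequality, shows that replacing $u$ by $u-v$, where $v>0$, increases the angle after unit time by at least $v/C$. Since $M_k$ differs from $\Psi(k+1,k)$ by $O(\eps\delta+\sigma\delta)$, assertion (3) follows by comparison.

For (2) we use the standard relation between the length of a band and the growth of solutions (cf. \cite{Av}). Let $u\in\Gamma$, and let $\Xi(u,w_*)$ be symmetric of norm at least $\nu$. For $|w-w_*|\leq\nu/(10\Lambda\eps)$ we have $|\Xi(u,w)-\Xi(u,w_*)|\leq\nu/10$. In an orthonormal eigenbasis of $\Xi(u,w_*)$, with the expanding vector first, this gives
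$$
(\psi_1^2-\psi_2^2)'\geq\nu|\psi|^2\geq\nu(\psi_1^2-\psi_2^2)
$$
during a time $\nu/(10\Lambda\eps\delta)$. Therefore
\begin{equation}\label{E:grow}
\sup_{s,s'}|\Psi(s,s')|\geq\exp\big(\nu^2/(C\eps\delta)\big).
\end{equation}

Now let $u\in\calE$. By Floquet theory, $\Psi(s,s')=P(s)R_{r(s-s')}P(s')^{-1}$, where $r=r(u)$ and $P$ is $T$-periodic with values in $SL(2,\RR)$. Differentiating the identity $\tr\Psi(T,0)=2\cos(Tr)$ in $u$, we get
$$
r'(u)=-\frac1{2T}\int_0^T\tr\big(P^T(J\partial_u\Xi)P\big)\,ds\leq-\frac1{2\Lambda T}\int_0^T|P|^2\,ds .
$$
Since $P'=\Xi P-rPJ$, the norm of $P$ changes by a bounded factor in unit time. Hence the last integral is at least $\max|P|^2/C\geq\sup|\Psi|/C$.

By \eqref{E:grow} we conclude that $|r'|\geq(\delta/C)\exp(\nu^2/(C\eps\delta))$ on $\calE\cap\Gamma$. The total variation of $r$ is $O(\eps)$, and (2) follows.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

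\subsection{Choice of parameters}
In this section the constants $C$, and those implicit in $O(\cdot)$, depend only on $h$. Let $\kappa>0$ be a small number, also depending only on $h$. Put
$$
c=\kappa/1000,\qquad \gamma_1=\min(\gamma/2,1/100),\qquad \tau_1=10(\tau+2).
$$
Choose $\eps_0<c/2$ so small that Corollary \ref{C:lower} holds, and that the construction of \S\ref{SS:tr} works, with $|B-I|_{\omega'}\leq\kappa$, whenever $\|V\|_{h'}<\eps_0$ and $\rho\in[\pi/3,2\pi/3]$. This choice does not depend on $h'$ or $K$.

Fix $\alpha\in\DC(\gamma,\tau)$ and a trigonometric polynomial $V$ with $\|V\|_h<\eps_0$. Pick $h'>h$ with $\|V\|_{h'}<\eps_0$. For a large integer $K$ let $\lambda=(K,1)$ and
$$
\eps=e^{-(h+h')K/2},\qquad q\ \text{a prime in }[\kappa/\eps,2\kappa/\eps],\qquad g=e^{-hq/(10K)},\qquad\delta=g^3 .
$$
The symbol $o(\cdot)$ refers to $K\to\infty$. Note that $g$ is smaller than every power of $\eps$.

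For $m\in\ZZ^2$ put $\ell(m)=m_1-Km_2$. The kernel of $\ell$ is $\ZZ\lambda$. For $n>0$ the vector
$$
m^{(n)}=\big(n-K\lfloor n/K\rfloor,\,-\lfloor n/K\rfloor\big)
$$
satisfies $\ell(m^{(n)})=n$ and $|m^{(n)}|\leq K+n/K$.

Theorem \ref{T:main} will be deduced from two lemmas.

\begin{Lem}\label{L:arith}
For large $K$ there are $\beta\in\frac{2\pi}q\ZZ\setminus2\pi\ZZ$ and a set $\calN$ of at least $q/160$ integers in $[q/40,q/20]$ with the following properties.

a) The frequency $\alpha^0=(\beta,-K\beta)$ is within $O(1/K)$ of $\alpha$ in $\TT^2$.

b) For each $n\in\calN$ there is $\rho_n\in[\pi/3,2\pi/3]$ such that $2\rho_n\equiv n\beta$ modulo $2\pi$ and $(\alpha^0,\rho_n)$ is $K$-admissible.
\end{Lem}

Observe that $m\cdot\alpha^0=\ell(m)\beta$. For $n\in\calN$ choose $E_n$ with $\rot_0(\alpha^0,A_{E_n,V})=\rho_n$, and let $I_n=[E_n-\eps/2,E_n+\eps/2]$. For $t\in[0,1]^\calN$ define
$$
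W_t(x)=\eps\cos(\lambda\cdot x)+g\sum_{n\in\calN}t_n\cos(m^{(n)}\cdot x),\qquad \alpha'=\alpha^0+(\delta/K,0).
$$
Then $\lambda\cdot\alpha'=\delta$. The first term of $W_t$ tends to zero in $\calA_h$ because $h'>h$. The second has norm $o(\eps)$ because $|m^{(n)}|\leq K+q/(20K)$.

\begin{Lem}\label{L:window}
For large $K$ the intervals $I_n$ are disjoint and lie in $[-2,2]$, and
$$
\int_{[0,1]^\calN}|\Sigma(\alpha',V+W_t)\cap I_n|\,dt\leq C\kappa\eps\qquad(n\in\calN).
$$
\end{Lem}

\subsection{Proof of Lemma \ref{L:arith}}
Choose $\beta_*$ within $\pi/K$ of $\alpha_1$ with $K\beta_*\equiv-\alpha_2$ modulo $2\pi$. The set of $\beta\in\TT$ such that $|j\beta|_\TT<2K^{-10}$ for some $1\leq j\leq K^5$ has measure at most $4K^{-5}$. So some point within $K^{-2}$ of $\beta_*$ avoids this set. Let $\beta$ be the multiple of $2\pi/q$ nearest to that point. As $q$ is exponentially large, a) holds and
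\begin{equation}\label{E:beta}
|j\beta|_\TT\geq K^{-10}\qquad(1\leq j\leq K^5).
\end{equation}

Let us check \eqref{E:D1}. If $0<|m|\leq K^{1/(\tau+2)}$, then
$$
|m\cdot\alpha^0|_\TT\geq\gamma|m|^{-\tau}-C|m|/K\geq\tfrac12\gamma|m|^{-\tau}.
$$
If $K^{1/(\tau+2)}<|m|\leq2K$ and $m\notin\ZZ\lambda$, then $0<|\ell(m)|\leq2K^2$. So \eqref{E:beta} gives $|m\cdot\alpha^0|_\TT\geq K^{-10}\geq|m|^{-\tau_1}$.

The values $2\rho\in[2\pi/3,4\pi/3]$ which satisfy \eqref{E:D2} for $\alpha^0$ form a union of $O(K^2)$ intervals. Their total length is at least $2\pi/3-11\gamma_1>0.3\cdot2\pi$. By the Erd\H os--Tur\'an inequality and \eqref{E:beta}, the points $n\beta$ with $q/40\leq n\leq q/20$ have discrepancy at most
$$
C\Big(K^{-5}+\frac1q\sum_{j\leq K^5}\frac{K^{10}}j\Big)=O(K^{-5}).
$$
Hence a proportion of at least $0.3-o(1)$ of them lies in those intervals. This gives at least $q/160$ values of $n$. \qed

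\subsection{Proof of Lemma \ref{L:window}}
Fix $n\in\calN$ and write $\rho=\rho_n$, $\mu=m^{(n)}$ and $w=\lambda\cdot x$. All estimates below are uniform in $n$ and $t$. We use the weight
$$
\omega(m)=\frac h2\Big(\frac{|m_1|}K+|m_2|\Big),
$$
which satisfies
\begin{equation}\label{E:omega}
\frac{h|\ell(m)|}{2K}\leq\omega(m)\leq\frac{h|m|}2,\qquad\omega(j\lambda)=h|j| .
\end{equation}

\smallskip\noindent\emph{Step 1. The intervals are disjoint.}
Apply \S\ref{SS:tr} to $\alpha^0$ and $E_n$. For $m\in\ZZ\lambda\setminus\{0\}$, and for $|m|>2K$, we have $\omega(m)-h'|m|\leq-h'K$. Hence the functions in \eqref{E:conj} satisfy
\begin{equation}\label{E:F}
|F|_\omega\leq Ce^{-h'K}=o(\eps),\qquad|Q-Q_\rho|_\omega=O(\kappa).
\end{equation}
Taking $W=0$ and using \eqref{E:rot}, we see that $\rot_0(\alpha^0,A_{E,V})=\rho_n+O(\eps)$ for $E\in I_n$. Since $q$ is prime, the numbers $\rho_n$ are at least $\pi/q\geq\eps/\kappa$ apart. So the $I_n$ are disjoint if $\kappa$ is small. They lie in $[-2,2]$ because $|E_n|\leq1+\eps_0$.

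\smallskip\noindent\emph{Step 2. A normal form over $\alpha^0$.}
For complex $u$ with $|u|\leq4\eps$ write $e^Fe^{(u-W_t)Q}=e^G$. We have $|W_t|_\omega=O(\eps)$, so by \eqref{E:F}
$$
|G-(u-\eps\cos w)Q_\rho|_\omega=O(\kappa\eps),\qquad
|\partial_{t_n}G+g\cos(\mu\cdot x)Q_\rho|_0=O(\kappa g).
$$
Let $\eta=1/q$. Then $|G|_\omega=O(\eps)=O(\kappa\eta)$, so Lemma \ref{L:elim} applies. It yields $Y$ with $|Y|_\omega=O(\kappa)$, and $X=\Phi(G)$.

The $\eta$-resonant modes are $e^{im\cdot x}J$ with $\ell(m)\equiv0$ and $e^{im\cdot x}P_\pm$ with $\ell(m)\equiv\pm n$, modulo $q$. Neither $n$ nor $2n$ is divisible by $q$. With $a,b$ as in \eqref{E:Q}, Lemma \ref{L:elim} for the weights $\omega$ and $0$ therefore gives
\begin{gather}
|X+a(u-\eps\cos w)J|_\omega=O(\kappa\eps),\label{E:X}\\
\big|\partial_{t_n}X+\tfrac g2\big(be^{i\mu\cdot x}P_++\bar be^{-i\mu\cdot x}P_-\big)\big|_0=O(\kappa g).\label{E:Xt}
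\end{gather}
Here $a=2|b|$ is bounded above and below by absolute constants.

A resonant mode with $\ell(m)\notin\{0,n,-n\}$ has $|\ell(m)|\geq19q/20$, so $e^{-\omega(m)}\leq g^4$ by \eqref{E:omega}. Put $\theta=\mu_1\delta/(2K)\in[0,\delta]$. For real $u$ we can thus write, uniformly in $x$,
\begin{equation}\label{E:nf}
X(x)=\big(p(u,w)+\theta\big)J+z(u,w)e^{i\mu\cdot x}P_++\overline{z(u,w)}e^{-i\mu\cdot x}P_-+O(g^4).
\end{equation}
Here $p+\theta$ collects the $J$-modes with $\ell(m)=0$, and $ze^{i\mu\cdot x}$ collects the $P_+$-modes with $\ell(m)=n$. For $|u|\leq2\eps$, estimates \eqref{E:X}, \eqref{E:Xt} and Cauchy's estimate in $u$ give
\begin{equation}\label{E:p}
\begin{gathered}
p=-a(u-\eps\cos w)+O(\kappa\eps),\qquad\partial_up=-a+O(\kappa),\\
\partial_wp=O(\eps),\qquad\partial_{t_n}p=O(g).
\end{gathered}
\end{equation}
The modes $m=\mu+j\lambda$ which contribute to $z$ have $\omega(m)\geq hq/(80K)\to\infty$ and $|j|\leq1+C\omega(m)$. Since $|X|_\omega=O(\eps)$, we obtain in the same way
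\begin{equation}\label{E:z}
|z|+|\partial_wz|=o(\eps),\qquad\partial_uz=o(1),\qquad\partial_{t_n}z=-gb/2+O(\kappa g).
\end{equation}
Consequently $\Xi=pJ+zP_++\bar zP_-$ satisfies \eqref{E:hyp}, with $\Lambda$ depending only on $h$. Let $r$ and $\calE$ be as in \S\ref{SS:per}. They depend on $n$ and $t$, but not on the phase $x$.

\smallskip\noindent\emph{Step 3. Passing to $\alpha'$.}
The map $D=U_\rho Be^Y$ conjugates $A_{E_n+u,V+W_t}$ over $\alpha^0$ to $R_\rho e^X$. Since $|m_1|/K\leq C\omega(m)$, we have
$$
K^{-1}|\partial_{x_1}D|\leq C|Be^Y-I|_\omega=O(\kappa).
$$
So $D(x+\alpha')^{-1}D(x+\alpha^0)=I+O(\kappa\delta)$. Over $\alpha'$, the same map $D$ therefore conjugates $A_{E_n+u,V+W_t}$ to $R_\rho e^Xe^{O(\kappa\delta)}$.

Fix $x\in\RR^2$, let $x_k=x+k\alpha'$, and change coordinates at time $k$ by $R_{\mu\cdot x_k/2}$. We have $\rho-\mu\cdot\alpha'/2\in-\theta+\pi\ZZ$. By \eqref{E:nf}, the $k$-th matrix becomes, up to a fixed rotation by a multiple of $\pi$,
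$$
R_{-\theta}\,e^{\Xi(u,\lambda\cdot x+k\delta)+\theta J+O(g^4)}\,e^{O(\kappa\delta)}
=e^{\Xi(u,\lambda\cdot x+k\delta)}\,e^{O(\kappa\delta)}.
$$
In the last equality we used that $g^4$ and $\eps\theta$ are $o(\delta)$. By Proposition \ref{P:per}(3) there is $C_2=C_2(h)$ such that for $|u|\leq\eps$
$$
r(u+C_2\kappa\delta)\leq\rot_x(\alpha',A_{E_n+u,V+W_t})-\rho-\theta\leq r(u-C_2\kappa\delta).
$$

Suppose that $|u|\leq\eps/2$ and that the distance from $u$ to $\calE$ exceeds $2C_2\kappa\delta$. Then the rotation number is constant near $E_n+u$ for every $x$, so $E_n+u\notin\Sigma(\alpha',V+W_t)$. By Proposition \ref{P:per}(1), the set $\calE$ consists of $O(\eps/\delta)$ intervals. Hence
\begin{equation}\label{E:meas}
|\Sigma(\alpha',V+W_t)\cap I_n|\leq\big|\calE\cap[-\eps/2,\eps/2]\big|+C\kappa\eps .
\end{equation}

\smallskip\noindent\emph{Step 4. The bands are thin.}
By \eqref{E:p}, for each $w$ and $t$ the equation $p(u,w)=0$ has a unique solution $u=v(w,t)$ in $[-2\eps,2\eps]$, and
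$$
v=\eps\cos w+O(\kappa\eps),\qquad\partial_wv=O(\eps),\qquad\partial_{t_n}v=O(g).
$$
In particular, the range of $v(\cdot,t)$ contains $[-\eps/2,\eps/2]$. Put $\zeta(w,t)=z(v(w,t),w)$. The matrix $\Xi(v(w,t),w)$ is symmetric, of norm $2|\zeta(w,t)|$.

By \eqref{E:z}, $\partial_{t_n}\zeta=-gb/2+O(\kappa g)$. So when $w$ and the other coordinates of $t$ are fixed, the inequality $|\zeta|<\kappa g$ holds on a set of $t_n$ of measure $O(\kappa)$. By Fubini's theorem, the sets $S_t=\{w:|\zeta(w,t)|<\kappa g\}$ satisfy
\begin{equation}\label{E:fub}
\int|S_t|\,dt=O(\kappa).
\end{equation}

Apply Proposition \ref{P:per}(2) with $\nu=\kappa g$. Since $\delta=g^3$, we get
$$
|\calE\cap\Gamma|\leq C\eps g^{-3}\exp\big(-\kappa^2/(C\eps g)\big)=o(\eps).
$$
The set $[-\eps/2,\eps/2]\setminus\Gamma$ is contained in $v(S_t,t)$, which has measure at most $C\eps|S_t|$. Thus the right-hand side of \eqref{E:meas} is at most $C\eps(|S_t|+\kappa)$. Integrating in $t$ and using \eqref{E:fub} finishes the proof. \qed

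\subsection{Proof of Theorem \ref{T:main}}
Assertion (1) is Corollary \ref{C:lower}. To prove (2), take $\kappa$ so small that $C\kappa\leq1/2$ in Lemma \ref{L:window}. Summing over $n$, we find $t$ such that $\Sigma(\alpha',V+W_t)$ misses a subset of $[-2,2]$ of measure at least
$$
\frac\eps2\cdot\frac q{160}\geq\frac\kappa{320}>3c .
$$
For large $K$ we have $\|V+W_t\|_h<\eps_0$, so the spectrum lies in $[-2-\eps_0,2+\eps_0]$. Therefore
$$
|\Sigma(\alpha',V+W_t)|<4+2\eps_0-3c<4-2c .
$$
As $K\to\infty$, we have $\alpha'\to\alpha$ and $\|W_t\|_h\to0$.

For $\alpha\in\DC(\gamma,\tau)$ and $j\geq1$, let $\mathcal O(\alpha,j)$ be the set of $V$ in the ball $\|V\|_h<\eps_0$ such that $|\Sigma(\alpha',V)|<4-2c$ for some $\alpha'$ within $1/j$ of $\alpha$. This set is open by upper semi-continuity. Its closure contains all trigonometric polynomials in the ball, by what we have just shown, so it is dense.

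Intersect the sets $\mathcal O(\alpha,j)$ over all $j$ and over a countable dense set of $\alpha\in\DC(\gamma,\tau)$. The result is a dense $G_\delta$ set. For $V$ in it, the closure of $\{\alpha':|\Sigma(\alpha',V)|<4-2c\}$ contains a dense subset of $\DC(\gamma,\tau)$, and hence all of $\DC(\gamma,\tau)$. \qed

\end{document}
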